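\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\RE}{\mathbb R}
\newcommand{\CX}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\OCP}{\overline{\CX P^2}}
\newcommand{\cR}{\mathcal R}
\newcommand{\bb}{\mathfrak b}
\newcommand{\hg}{\widehat g}
\newcommand{\ve}{\varepsilon}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propn}[equation]{Proposition}

\begin{document}

\title[Anti-self-dual metrics of prescribed scalar curvature]{Stable existence and uniqueness for anti-self-dual metrics of prescribed scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Summary}
Let $M$ be a closed, connected, oriented $4$-manifold and put $M_N=M\sharp N\OCP$. The curvature operator of a metric $g$ on $M$ has a block
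$$
\cR_g=W^++\frac{s}{12}\,I:\Lambda^+\to\Lambda^+,
$$
and $g$ is anti-self-dual (ASD) exactly when this block is a multiple of the identity. The fundamental existence theorem, due to Taubes \cite{T92}, says that $M_N$ carries an ASD metric when $N$ is large. It leaves two questions open.

The first concerns the scalar curvature. Much of the theory needs $s\geq0$. Positivity gives Hitchin's vanishing theorems on the twistor space \cite{Hi}, and scalar-flat ASD metrics minimize the $L^2$-norm of the whole curvature tensor \cite{LM}. Neither condition can always be achieved by blowing up; for instance $s>0$ forces $b^+=0$ \cite{L86}. So one asks for which $M$ they can be. The second question concerns uniqueness: how are two ASD metrics on the same manifold related?

We give an answer to each, up to blowing up. The main result is that the elliptic equation $\cR=\kappa I$ is stably as flexible as the open condition $\cR>\kappa I$:
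\begin{quote}
{\em Every metric on $M$ with $\cR_g>\kappa I$ is the Gromov--Hausdorff limit of unobstructed ASD metrics of constant scalar curvature $12\kappa$ on the manifolds $M_N$, as $N\to\infty$.}
\end{quote}
This is Theorem~\ref{resA}, where the scalar curvature may also be variable. It contains Taubes's theorem, which is not used in the proof.

It follows (Theorem~\ref{resB}) that some $M_N$ has an ASD metric with $s>0$ if and only if some $M_N$ has a metric with $\cR>0$. The same criterion governs scalar-flat ASD metrics that are not locally K\"ahler. The stable existence problem for these metrics is thus reduced to a curvature inequality, and one that is preserved by Ricci flow.

The construction works in families and answers the second question (Theorem~\ref{resC}). Any two ASD metrics on $M$, obstructed or not, are the two ends of a path of ASD metrics on $M_N$. More generally, every sphere of ASD metrics on $M$ bounds a ball of ASD metrics on $M_N$. This is an analogue for metrics of Taubes's theorem on the stable topology of instanton moduli spaces \cite{T89}.

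As far as we know, earlier constructions of ASD metrics with $s\geq0$ either exploit a special structure \cite{Po,L91,J,KLP,RoS}, or glue together spaces that are already ASD. The gluing theory is due to Donaldson and Friedman \cite{DF}, Floer \cite{F}, and Kovalev and Singer \cite{KS}. The sign of the scalar curvature under gluing is studied in \cite{Ka,LM}. Here the metric one starts from satisfies no equation at all.

Two well-known problems are not settled here. We do not classify the manifolds with $\cR>0$. And although our metrics are unobstructed, we do not prove Singer's conjecture (see \cite{GG}) that every ASD metric with $s>0$ is.

\subsection{Strategy}
Seen from a distance, a Burns metric of size $a$ on the blow-up of $\CX^2$ acts in the linearized equation as a point source $\pi^2a^2P$. Here $P$ is the projection of $\Lambda^+$ onto the K\"ahler form. Positive combinations of such projections give all the positive-definite endomorphisms of $\Lambda^+$, and this explains the hypothesis. We insert Burns metrics of size about $\ell^2$ at points about $\ell$ apart, so that their sources average to $\cR_g-\kappa I$.

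The idea of cancelling $W^+$ with many small copies of $\OCP$ is Taubes's. Balancing the sizes of Burns metrics against obstructions is familiar from the work of Arezzo and Pacard \cite{AP}, and our scaling is the critical one for perforated domains \cite{CM}. The statement is also close in spirit to Lohkamp's theorem on lowering scalar curvature \cite{Lo}.

The difficulty is to invert the linearized operator uniformly in $N$. We treat the sizes as unknowns, and use them to cancel the mean of the right-hand side separately in each cell of diameter about $\ell$. The remainder generates a field that decays just fast enough to be cut off. The resulting parametrix is local, so no spectral theory on $M$ is needed.

\subsection{Contents}
The paper is arranged as follows.
\begin{quote}
\S2: The equation, its linearization and the Burns metric.

\S3: The choice of points, and the approximate solutions.

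\S4: A uniformly bounded right inverse for the linearization.

\S5: Solution of the nonlinear equation, and regularity.

\S6: Statements and proofs of the main theorems.

\S7: A necessary condition for approximation, which shows that Theorem~\ref{resA} is sharp in many cases.
\end{quote}

\section{The equations}

\subsection{The operator}
For a metric $\gamma$ let $E_\gamma$ be the bundle of symmetric endomorphisms of $\Lambda^+_\gamma$. Given a function $\phi$, the equation
\begin{equation}\label{eqn}
\cR_\gamma=\phi I
\end{equation}
says that $\gamma$ is ASD with scalar curvature $12\phi$.

Any two metrics are related by $\gamma=\gamma_0(A\cdot,A\cdot)$ with $A$ positive and $\gamma_0$-symmetric. We always identify $E_\gamma$ with $E_{\gamma_0}$ by means of $A$. This identification is isometric and preserves $I$. Write $F_{\gamma_0}(\gamma)$ for $\cR_\gamma$ viewed as a section of $E_{\gamma_0}$. Primes denote derivatives in $\gamma$, and $L_\gamma=F_\gamma'(\gamma)$.

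If $\gamma$ is ASD, then
\begin{equation}\label{lin}
L_\gamma h=D_\gamma h_0+\tfrac1{12}s'_\gamma(h)I,
\end{equation}
where $h_0$ is the trace-free part of $h$ and $D_\gamma$ is the linearization of $W^+$. The operator $D_\gamma$ is conformally invariant and is the last map in the elliptic deformation complex \cite[\S3.2]{KS}. Thus its symbol is onto, and it annihilates trace-free Lie derivatives of $\gamma$. One calls $\gamma$ {\em unobstructed} if $D_\gamma$ is onto. By \eqref{lin}, this holds whenever $L_\gamma$ is onto.

If $\gamma$ is also scalar-flat then, with $\Delta=\operatorname{tr}\nabla^2$,
\begin{equation}\label{conf}
L_\gamma(u\gamma)=-\tfrac14(\Delta u)I.
\end{equation}
Applying this to flat metrics, we see that the symbol of $L_\gamma$ is onto for every $\gamma$.

\subsection{Scaled estimates}
Fix $0<\alpha<1$. Say that $\gamma_0$ is {\em bounded at scale $\rho$} near a point if, in some coordinates on a ball of fixed radius about the point, $\rho^{-2}\gamma_0$ is uniformly equivalent to the euclidean metric and bounded in $C^{4,\alpha}$. Let $|T|_m$ denote the $C^{m,\alpha}$-norm of a tensor on this ball, measured with $\gamma_0$, with a factor $\rho^l$ for the $l$-th derivative and $\rho^{m+\alpha}$ for the H\"older seminorm.

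The map $F$ is smooth from $C^{4,\alpha}$ to $C^{2,\alpha}$ in both metrics jointly, and curvature scales as length$^{-2}$. So if $\gamma,\gamma_1$ are uniformly equivalent to $\gamma_0$, with $|\gamma|_4$ and $|\gamma_1|_4$ bounded, then
\begin{gather}
|F'_{\gamma_0}(\gamma)h|_2\leq C\rho^{-2}|h|_4,\qquad
|F''_{\gamma_0}(\gamma)(h,h_1)|_2\leq C\rho^{-2}|h|_4|h_1|_4,\label{sc1}\\
|L_\gamma h-L_{\gamma_1}h|_2\leq C\rho^{-2}|\gamma-\gamma_1|_4|h|_4.\label{sc2}
\end{gather}
We use two further facts without comment. The size of $F_{\gamma_0}(\gamma)-\phi I$ is independent of $\gamma_0$ up to a bounded factor. And identifying $E_\gamma$ with $E_{\gamma_0}$ by way of $E_{\gamma_1}$ changes the identification by $O(|\gamma-\gamma_1|_4)$.

\subsection{The Burns metric}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $e$ be the euclidean metric on $\CX^2$ and $r=|z|$. For $a>0$ the Burns metric $\bb_a$ has K\"ahler form
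$$
\tfrac i2\partial\overline\partial(r^2+a^2\log r^2).
$$
It is a smooth scalar-flat K\"ahler metric on the blow-up of $\CX^2$ at the origin \cite{L91}, and $\bb_a\geq e$. A K\"ahler metric has $\cR=(s/4)P$, where $P$ is the orthogonal projection onto the K\"ahler form. Hence $\cR_{\bb_a}=0$. The metrics $\bb_a$ are homothetic, and $\bb_a$ is bounded at scale $\rho=\max(a,r)$.

Let $H$ be the symmetric tensor corresponding to $\frac i2\partial\overline\partial(\chi(r)\log r^2)$. It is smooth on the blow-up, and
\begin{equation}\label{affine}
\bb_a=e+a^2H\ \text{ on }\{r\leq1\},\qquad |H|_4\leq C\rho^{-2}.
\end{equation}
In particular the Burns metrics form an {\em affine} family of solutions on a fixed manifold.

For a K\"ahler variation of $e$ with potential $\psi$ one has $s'=-\frac14\Delta^2\psi$. So away from the origin
\begin{equation}\label{source}
L_eH=-\zeta(r)P,\qquad \zeta=\tfrac1{16}\Delta^2(\chi\log r^2),\qquad \int_{\RE^4}\zeta=\pi^2.
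\end{equation}
Indeed $\Delta\log r^2=4r^{-2}$ is harmonic for $r>0$. Hence $\zeta$ is supported in $\{1\leq r\leq2\}$, and $16\int\zeta=-\int_{r=1}\partial_r(4r^{-2})=16\pi^2$.

\section{Gluing many Burns metrics}

\subsection{Data}\label{data}
We are given a metric $g$ on $M$, a function $\phi$, a positive-definite section $B$ of $E_g$, all smooth, and a number $\eta\in(0,1]$, such that
\begin{equation}\label{hyp}
\cR_g-\phi I=\eta B.
\end{equation}
We allow these to depend smoothly on a parameter $t$ in a closed ball $\DD$. In that case $\eta$ may vanish on $\partial\DD$, and we shall solve \eqref{eqn} for $t$ in the interior. For Theorems~\ref{resA} and~\ref{resB} one can ignore $t$ and take $\eta=1$.

Constants $C$ depend only on bounds for $g$, $g^{-1}$, $\phi$, $B$, $B^{-1}$ and their derivatives. They never depend on $N$, $\eta$ or $t$.

\subsection{Clusters}
Fix an auxiliary metric on $M$. For small $\ell_0$, a maximal $\ell_0$-separated set $\{q_j\}$ has between $\nu_1\ell_0^{-4}$ and $\nu_2\ell_0^{-4}$ points, where $\nu_1,\nu_2>0$ are fixed. Given any large $N$, define $\ell_0$ by $N=6\nu_2\ell_0^{-4}$. We can then write $N=\sum n_j$ with $6\leq n_j\leq n_0:=\lceil6\nu_2/\nu_1\rceil$. Within distance $\ell_0/4$ of $q_j$ choose a {\em cluster} of $n_j$ points $p_i$, $i\in I_j$, at least $\ell_0/4n_0$ apart.

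Let $\ell$ be a fixed small multiple of $\ell_0$, and put
$$
\hg=\ell^{-2}g,\qquad \ve=\ell\sqrt\eta\leq\ell.
$$
Until \S\ref{main}, lengths and H\"older norms on $M$ refer to $\hg$. We may arrange the following, with a partition of unity $\{\psi_j\}$ independent of $t$:
\begin{itemize}
\item the points $p_i$ are at least $10$ apart;
\item a ball of radius $K\geq1$ contains at most $CK^4$ of the $q_j$;
\item the $j$-th cluster and the support of $\psi_j$ lie within distance $C$ of $q_j$;
\item $\psi_j\geq0$, $\int\psi_j\geq C^{-1}$, and the derivatives of $\psi_j$ are uniformly bounded.
\end{itemize}
Equation \eqref{hyp} becomes
\begin{equation}\label{hyp2}
\cR_{\hg}-\ell^2\phi I=\ve^2B.
\end{equation}

\subsection{Sizes and directions}
Choose oriented normal coordinates $y$ at $q_j$. On a ball of any fixed radius $\hg=|dy|^2+O(\ell^2)$, with derivatives. There we regard sections of $E_{\hg}$ as functions with values in the symmetric $3\times3$ matrices. The matrices $B_j=\int\psi_jB\,dy$ range over a compact set of positive-definite matrices.

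For each $n\in[6,n_0]$ fix $n$ non-zero vectors $v_i\in\RE^3$ such that the $v_i\otimes v_i$ span the symmetric matrices and have sum $I$. (Any spanning system can be normalized in this way by a linear map.) Use the system with $n=n_j$ to define $\lambda_i>0$ and a rank-one projection $P_i$, for $i\in I_j$, by
$$
\pi^2\lambda_iP_i=(B_j^{1/2}v_i)\otimes(B_j^{1/2}v_i).
$$
Then $C^{-1}\leq\lambda_i\leq C$ and
\begin{equation}\label{bal0}
\pi^2\sum_{i\in I_j}\lambda_iP_i=\int\psi_jB\,dy.
\end{equation}
Moreover, the map $(c_i)_{i\in I_j}\mapsto\sum c_iP_i$ onto the symmetric matrices has a uniformly bounded right inverse.

Transport the frame at $q_j$ radially to $p_i$, and let $x$ be the corresponding normal coordinates there. On a ball of fixed radius, $x=y-y(p_i)+O(\ell^2)$. Put $r_i=|x|$ and $e_i=|dx|^2$. Give this chart the constant complex structure whose K\"ahler form is a positive multiple of $B_j^{1/2}v_i\in\Lambda^+$, and blow up the origin. These complex structures are compatible with the orientation, so doing this for all $i$ produces
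$$
\sigma:X\to M,\qquad X\cong M_N.
$$
We write $\phi$ also for $\phi\circ\sigma$, and $r$ for the distance to the nearest $p_i$.

Let $H_i$ and $\bb_{i,a}$ be the copies of $H$ and $\bb_a$ in the $i$-th chart, and let $\bb_i=\bb_{i,\ve\sqrt{\lambda_i}}$. Define a section of $E_{\hg}$ by
$$
Z_i=\zeta(|y-y(p_i)|)P_i .
$$
It is supported in $\{1/2\leq r_i\leq3\}$, and by \eqref{source}
\begin{equation}\label{Z}
\int Z_i\,dy=\pi^2P_i,\qquad L_{e_i}H_i=-Z_i+O(\ell^2)\quad(r_i>0).
\end{equation}

All these choices can be made smoothly in $t$, with the $p_i$ fixed. The manifolds $X$ then form a smooth fibre bundle over $\DD$, which we trivialize.

\subsection{The approximate solution}
Let $k$ be a smooth symmetric tensor on $M$, to be chosen in \S\ref{nonlin}. Put $\beta=1-\sum\chi(r_i/\ve)$ and define a metric on $X$ by
$$
g_*=\beta(\hg+\ve^2k)+\sum_i\chi(r_i/\ve)e_i+\ve^2\sum_i\lambda_iH_i.
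$$

\subsubsection{Convention}
We write $C'$ for constants that may also depend on a bound for $\|k\|_{C^{4,\alpha}}$. We write $o(1)$ for quantities that tend to $0$ as $\ell\to0$, uniformly in $\eta$ and $t$, when this bound is fixed. Throughout, $\ell$ is small in terms of the bound.

\subsubsection{First properties}
Let $\rho=\min(1,\max(\ve,r))$. Since $|\hg-e_i|_4\leq C\ell^2r_i^2$ at scale $r_i$, we have, at scale $\rho$,
\begin{align}
|g_*-\bb_i|_4&\leq C\ell^2\rho^2+C'\ve^2&&\text{on }\{r_i\leq1\},\label{in}\\
|g_*-\hg|_4&\leq C'\ve^2\rho^{-2}&&\text{on }\{r\geq\ve\}.\label{out}
\end{align}
So $g_*$ is a Riemannian metric, bounded at scale $\rho$ with constants independent of $k$. From now on $F=F_{g_*}$ and $L_*=L_{g_*}$.

\subsubsection{Function spaces}
Put $\|T\|_{m,\nu}=\sup\rho^\nu|T|_m$. Let $V$ be the space of $C^{2,\alpha}$ sections of $E_{g_*}$, with norm $\|\cdot\|_{2,5/2}$. Let $U$ be the space of pairs $(c,h)$, where $c=(c_i)\in\RE^N$ and $h$ is a $C^{4,\alpha}$ symmetric tensor on $X$, with norm
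$$
\|(c,h)\|=\max|c_i|+\|h\|_{4,1/2}.
$$
To $(c,h)$ we associate
$$
\gamma(c,h)=g_*+\ve^2\Big(h+\sum c_iH_i\Big).
$$
Since $\rho\geq\ve$, \eqref{affine} gives
\begin{equation}\label{near}
|\gamma(c,h)-g_*|_4\leq C\|(c,h)\|.
\end{equation}
Hence there is a fixed $\delta_0>0$ such that, for $\|(c,h)\|\leq\delta_0$, we have $|c_i|\leq\lambda_i/2$ and $\gamma(c,h)$ is a metric uniformly equivalent to $g_*$. On this ball we define
$$
\Theta(c,h)=\ve^{-2}\big(F(\gamma(c,h))-\ell^2\phi I\big)\in V.
$$
Our task is to find a zero of $\Theta$.

\section{Linear theory}

We invert the linearization first on the Burns metric, then on $M$, and finally on $X$.

\subsection{The Burns metric}

\begin{lemma}\label{burns}
The operator $L_{\bb_a}$ has a linear right inverse $f\mapsto h$ with $\|h\|_{4,1/2}\leq C\|f\|_{2,5/2}$. Here the weight is $\max(a,r)$, and $C$ is independent of $a$.
\end{lemma}

\begin{proof}
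The exponents differ by $2$, so by scaling we may take $a=1$. We pass to the conformal compactification, as in \cite[\S4.3]{KS}.

Put $r=\cot\theta$. Then $\overline g=\sin^4\theta\,\bb_1$ is the Fubini--Study metric on $\OCP$ minus a point $o$, and $\theta$ is the distance from $o$. A compact ASD Einstein manifold with $s>0$ is unobstructed \cite[\S8.2]{KS}. Therefore $\overline D=D_{\overline g}$ has the right inverse $\overline G=\overline D{}^*(\overline D\,\overline D{}^*)^{-1}$. This is a pseudodifferential operator of order $-2$, so the $l$-th derivatives of its kernel are $O(\mathrm{dist}^{-2-l})$.

Let $\|f\|_{2,5/2}=1$, and let $f_0$ be the trace-free part of $f$. View variations of a metric as endomorphisms of the tangent bundle. The equation $D_{\bb_1}h_0=f_0$ then becomes $\overline Dh_0=\overline f$, where
$$
\overline f=\sin^{-4}\theta\,f_0=O(\theta^{-3/2}).
$$
To estimate $\overline G\,\overline f$ at a point at distance $\theta$ from $o$, split $\overline f$ into a part supported within distance $\theta/2$ of the point and a part vanishing within distance $\theta/4$. Use the Schauder estimate for the first part and the kernel bound for the second. This gives
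$$
\nabla^l\overline G\,\overline f=O(\theta^{1/2-l})\qquad(1\leq l\leq4),
$$
with the corresponding H\"older bound. So $\overline G\,\overline f$ has a limit at $o$, and approaches it at the rate $\theta^{1/2}$.

Choose a cut-off linear vector field along which the trace-free Lie derivative of $\overline g$ has this value at $o$. Subtracting the Lie derivative from $\overline G\,\overline f$ gives a solution $h_0=O(\theta^{1/2})$. In other words, $\|h_0\|_{4,1/2}\leq C$.

Now $f-L_{\bb_1}h_0$ is a multiple of $I$. On an asymptotically euclidean $4$-manifold, $\Delta$ is an isomorphism from the space with norm $\|\cdot\|_{4,\nu}$ to that with norm $\|\cdot\|_{2,\nu+2}$, for $0<\nu<2$ \cite[\S9]{LP}. By \eqref{conf} we can therefore take $h=h_0+u\bb_1$ for a suitable function $u$.
\end{proof}

\subsection{Balanced sources on $M$}
Let $f$ be a $C^{2,\alpha}$ section of $E_{\hg}$, and let $c\in\RE^N$. Call $(f,c)$ {\em balanced} if
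$$
\int\psi_jf\,dy=\pi^2\sum_{i\in I_j}c_iP_i\quad\text{for every }j.
$$
Every $f$ is balanced by a vector $c(f)$, linear in $f$, with $\max|c_i(f)|\leq C\sup|f|$. By \eqref{bal0}, the pair $(B,\lambda)$ is balanced.

\begin{lemma}\label{cells}
For each large $K$ there is a constant $C_K$ such that, when $\ell$ is small in terms of $K$, the following holds. There is a linear map $T_K$ from balanced pairs to symmetric tensors on $M$ such that, if $\|f\|_{C^{2,\alpha}}+\max|c_i|\leq1$, then
$$
\|T_K(f,c)\|_{C^{4,\alpha}}\leq C_K,\qquad
\Big\|L_{\hg}T_K(f,c)+\sum c_iZ_i-f\Big\|_{C^{2,\alpha}}\leq\frac CK.
$$
If $(f,c)$ is smooth and depends smoothly on $t$, then the same is true of $T_K(f,c)$.
\end{lemma}

\begin{proof}
On $\RE^4$ the operator $L_e$ has constant coefficients, and its symbol $S(\xi)$ is homogeneous of degree $2$ and onto. The multiplier $S^*(SS^*)^{-1}$ is homogeneous of degree $-2$. It is therefore the Fourier transform of a kernel $G$ that is smooth away from $0$ and homogeneous of degree $-2$, and $L_e(G*f)=f$.

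In the coordinates $y$ at $q_j$, put
$$
f_j=\psi_jf-\sum_{i\in I_j}c_iZ_i,\qquad k_j=\chi(|y|/K)\,G*f_j.
$$
The function $f_j$ is bounded in $C^{2,\alpha}$ and supported in a ball of fixed radius. So $k_j$ is bounded in $C^{4,\alpha}$. By \eqref{Z} and the balancing condition, $\int f_j\,dy=0$. Hence, for large $|y|$,
$$
\nabla^l(G*f_j)=O(|y|^{-3-l}).
$$
It follows that $L_ek_j-f_j$ is $O(K^{-5})$ in $C^{2,\alpha}$. Replacing $L_e$ by $L_{\hg}$ changes this by at most $C_K\ell^2$, which is also $O(K^{-5})$ for small $\ell$.

Set $T_K(f,c)=\sum k_j$. Each $k_j$ is supported within distance $2K$ of $q_j$, so at most $CK^4$ of the supports meet a given unit ball. The total error is therefore $O(K^4\cdot K^{-5})$.
\end{proof}

\subsection{Comparison with the models}

\begin{lemma}\label{comp}
\begin{enumerate}
\item[(i)] If $\|(c,h)\|\leq\delta_0$ and $\gamma=\gamma(c,h)$, then
$$
\|F'(\gamma)H_i+Z_i\|_{2,5/2}\leq C\|h\|_{4,1/2}+o(1).
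$$
\item[(ii)] If $v$ is a symmetric tensor on $M$, then
$$
\|L_*(\beta v)-\beta L_{\hg}v\|_{2,5/2}\leq o(1)\|v\|_{C^{4,\alpha}}.
$$
\item[(iii)] If $h$ is supported in $\{r_i\leq1\}$, then
$$
\|L_*h-L_{\bb_i}h\|_{2,5/2}\leq o(1)\|h\|_{4,1/2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\{1/2\leq r_i\leq3\}$, both $\gamma$ and $g_*$ are $e_i+o(1)$, and \eqref{Z} applies. On $\{r_i\leq1/2\}$ we have $Z_i=0$. Differentiating the identity $F(\bb_{i,a})=0$ with respect to $a^2$ shows that $F'(\bb_{i,a})H_i=0$ there. Take $a^2=\ve^2(\lambda_i+c_i)$. By \eqref{affine} and \eqref{in},
\begin{equation}\label{in2}
|\gamma-\bb_{i,a}|_4\leq C\ell^2\rho^2+C'\ve^2+\ve^2\rho^{-1/2}\|h\|_{4,1/2}\quad\text{on }\{r_i\leq1\}.
\end{equation}
So \eqref{sc1} and \eqref{affine} give
$$
\rho^{5/2}|F'(\gamma)H_i|_2\leq C\ell^2\rho^{1/2}+C'\ve^2\rho^{-3/2}+C\ve^2\rho^{-2}\|h\|_{4,1/2}.
$$
The claim follows because $\ve\leq\rho\leq1$.

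(ii) On $\{r\leq2\ve\}$ each of the two terms is $O(\ve^{-2})\|v\|$. On $\{r\geq2\ve\}$ their difference is at most $C'\ve^2\rho^{-4}\|v\|$, by \eqref{sc2} and \eqref{out}. In both cases the weighted norm is at most $C'\ve^{1/2}\|v\|$.

(iii) This follows from \eqref{sc2} and \eqref{in}.
\end{proof}

The regions $\{r_i\leq3\}$ are disjoint and the norms are suprema. So these estimates may be summed over $i$ without loss.

\subsection{The main estimate}

\begin{propn}\label{inverse}
There is a constant $C_1$, independent of $k$, such that for all small $\ell$ the operator
$$
\Theta'(0):U\to V,\qquad (c,h)\mapsto L_*\Big(h+\sum c_iH_i\Big)
$$
has a right inverse $Q$ with $\|Q\|\leq C_1$. It can be chosen to depend continuously on $t$ in the interior of $\DD$.
\end{propn}

\begin{proof}
Let $f\in V$ have norm $1$. First use Lemma~\ref{burns} to solve $L_{\bb_i}h_i=\chi(4r_i)f$, and put
$$
h^{\rm in}=\sum_i\chi(2r_i)h_i,\qquad
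f^{\rm out}=f-\sum_iL_{\bb_i}\big(\chi(2r_i)h_i\big).
$$
Then $\|h^{\rm in}\|_{4,1/2}\leq C$. The section $f^{\rm out}$ vanishes on $\{r\leq1/4\}$, so it can be regarded as a section of $E_{\hg}$, with $\|f^{\rm out}\|_{C^{2,\alpha}}\leq C$.

Next let $c=c(f^{\rm out})$ and $v=T_K(f^{\rm out},c)$, and define
$$
Q_0f=(-c,\ h^{\rm in}+\beta v).
$$
The norm of $Q_0$ is bounded in terms of $K$. By Lemma~\ref{comp}, up to an error which is $o(1)$ in $V$ for fixed $K$,
$$
\Theta'(0)Q_0f=(f-f^{\rm out})+\beta L_{\hg}v+\sum c_iZ_i
=f+\beta\Big(L_{\hg}v+\sum c_iZ_i-f^{\rm out}\Big).
$$
By Lemma~\ref{cells}, $\|\Theta'(0)Q_0-1\|\leq C/K+o(1)$. Fix $K$ with $C/K\leq1/4$, and take $\ell$ small. Then $Q=Q_0(\Theta'(0)Q_0)^{-1}$ is the required right inverse.

For interior $t$, the operators $\Theta'(0)$ form a norm-continuous family between fixed H\"older spaces. The weighted norms at nearby values of $t$ agree up to a fixed factor. By a Neumann series, a right inverse at one value of $t$ thus extends continuously to nearby values, with the same bound up to a fixed factor. A convex combination of right inverses is a right inverse, so a partition of unity in $t$ completes the proof.
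\end{proof}

\section{Nonlinear theory}\label{nonlin}

\subsection{The error}

\begin{lemma}\label{error}
We have $\|\Theta(0)\|\leq C\big\|B+L_{\hg}k-\sum\lambda_iZ_i\big\|_{C^{2,\alpha}}+o(1)$.
\end{lemma}

\begin{proof}
There are three regions to consider.

On $\{r_i\leq2\ve\}$ we compare $g_*$ with $\bb_i$. By \eqref{in} and \eqref{sc1}, $|F(g_*)-\ell^2\phi I|_2\leq C'$. This contributes at most $C'\ve^{-2}\ve^{5/2}=o(1)$.

In the other two regions we may use $F_{\hg}$ in place of $F$. On $\{2\ve\leq r_i\leq1\}$ write
$$
g_*=e_i+u+w,\qquad u=\hg-e_i+\ve^2k,\qquad w=\ve^2\lambda_iH_i.
$$
Both $e_i$ and $e_i+w$ have $\cR=0$. Therefore
$$
F_{\hg}(g_*)-F_{\hg}(\hg+\ve^2k)=\int_0^1\!\!\int_0^1F_{\hg}''(e_i+\tau_1u+\tau_2w)(u,w)\,d\tau_1d\tau_2.
$$
By \eqref{sc1} this is at most $C'\rho^{-2}(\ell^2\rho^2+\ve^2)\ve^2\rho^{-2}$, and contributes at most $C'(\ell^2+\ve^{1/2})=o(1)$. By \eqref{hyp2}, we also have
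$$
F_{\hg}(\hg+\ve^2k)-\ell^2\phi I=\ve^2(B+L_{\hg}k)+O(C'\ve^4)
$$
in $C^{2,\alpha}(M)$. Since $Z_i=O(\ell^2)$ in this region, the estimate holds there.

On $\{r\geq1\}$, Taylor's formula and \eqref{Z} give directly
$$
\ve^{-2}\big(F_{\hg}(g_*)-\ell^2\phi I\big)=B+L_{\hg}k-\sum\lambda_iZ_i+o(1).\qedhere
$$
\end{proof}

\subsection{Solution of the equation}
There is a constant $C_2$, independent of $k$, such that
\begin{equation}\label{lip}
\|\Theta'(c,h)-\Theta'(0)\|\leq C_2\|(c,h)\|+o(1)\quad\text{for }\|(c,h)\|\leq\delta_0.
\end{equation}
For variations of $h$, this follows from \eqref{sc1} and \eqref{near}. For variations of $c$, apply Lemma~\ref{comp}(i) at $(c,h)$ and at $0$.

We now choose the constants, in the following order.
\begin{enumerate}
\item Fix $\delta>0$ with $C_1\delta\leq\delta_0$ and $C_1^2C_2\delta\leq1/4$.
\item Put $k=-T_{K'}(B,\lambda)$. By Lemma~\ref{cells}, we can fix $K'$ so large that the first term on the right in Lemma~\ref{error} is at most $\delta/4$. Then $k$ is bounded in $C^{4,\alpha}$, independently of $\ell$.
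\item Take $\ell$ so small that all the preceding estimates hold, that $\|\Theta(0)\|\leq\delta/2$, and that the last term in \eqref{lip} is at most $1/(4C_1)$.
\end{enumerate}
On the ball $\|f\|\leq\delta$ in $V$, the map $f\mapsto f-\Theta(Qf)$ has derivative $(\Theta'(0)-\Theta'(Qf))Q$, of norm at most $1/2$. It moves the origin by at most $\delta/2$. So it is a contraction of the ball, and has a unique fixed point $f$, which depends continuously on $t$.

The metric $\gamma=\gamma(Qf)$ is a $C^{4,\alpha}$ solution of $\cR_\gamma=\ell^2\phi I$. Moreover $\Theta'(Qf)Q$ is invertible, so $F'(\gamma):C^{4,\alpha}\to C^{2,\alpha}$ is onto.

\subsection{Regularity}
The equation is underdetermined, so $\gamma$ need not be smooth. We replace it by a nearby solution that is. No uniformity in $N$ is needed for this.

\begin{lemma}\label{smooth}
Let $\gamma_t$ be a continuous family of $C^{4,\alpha}$ solutions of $\cR=\phi_tI$ on $X$, over an open ball, where $\phi_t$ is a smooth family of functions. Suppose each linearization is onto. Then there is a continuous family of $C^\infty$ solutions, with surjective linearizations, whose $C^2$-distance from $\gamma_t$ is less than any given positive continuous function of $t$.
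\end{lemma}

\begin{proof}
Use one fixed smooth metric on $X$ to define $F$ and formal adjoints, and let $0<\alpha'<\alpha$. The coefficients of order $l$ in $F'(\gamma)$ involve at most $2-l$ derivatives of $\gamma$. So $F'(\gamma)^*$ has $C^{2,\alpha'}$ coefficients when $\gamma\in C^{4,\alpha'}$. Consider the equation
\begin{equation}\label{fourth}
F\big(\gamma+F'(\gamma)^*u\big)=\phi_tI
\end{equation}
in $C^{0,\alpha'}$, for $\gamma$ and $u$ of class $C^{4,\alpha'}$.

At $(\gamma_t,0)$ the derivative in $u$ is $F'(\gamma_t)F'(\gamma_t)^*$. This has positive-definite symbol, and so is Fredholm of index zero. It is injective because $F'(\gamma_t)$ is onto. The implicit function theorem therefore gives a continuous solution $u(\gamma,t)$ on a neighbourhood of $\{(\gamma_t,t)\}$, with $u(\gamma_t,t)=0$.

By mollification and a partition of unity in $t$, choose a smooth family of smooth metrics $\gamma_t'$ as close to $\gamma_t$ in $C^{4,\alpha'}$ as we please. For $\gamma=\gamma_t'$, \eqref{fourth} is a determined elliptic system for $u$, of order four, with smooth coefficients. By Schauder theory $u$ is smooth, and continuous in $t$ in the $C^\infty$ topology. The metrics $\gamma_t'+F'(\gamma_t')^*u$ are the required solutions. Their linearizations are onto because the derivative of \eqref{fourth} in $u$ remains invertible.
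\end{proof}

Together with \eqref{out} and \eqref{in2}, this proves the following.

\begin{propn}\label{sol}
Given the data of \S\ref{data}, there is an $N_0$, independent of $\eta$ and $t$, with this property. For every $N\geq N_0$, the manifold $X\cong M_N$ has a smooth unobstructed ASD metric $\gamma$ with $\cR_\gamma=\ell^2\phi I$, depending continuously on $t$ in the interior of $\DD$. There are numbers $a_i\in[C^{-1}\ve,C\ve]$ such that, with two derivatives at scale $\rho$,
\begin{align}
|\gamma-\hg|&\leq C\ve^2\rho^{-2}&&\text{on }\{r\geq\ve\},\label{fin1}\\
|\gamma-\bb_{i,a_i}|&\leq C(\ell^2\rho^2+\ve^2\rho^{-1/2})&&\text{on }\{r_i\leq1\}.\label{fin2}
\end{align}
\end{propn}

\section{Main theorems}\label{main}

\subsection{Approximation by ASD metrics}

\subsubsection{Notation}\label{conv}
Let $\sigma_n:X_n\to M$ be blow-ups at finite sets $S_n$, and let $g_n$ be metrics on $X_n$. We say that $g_n$ {\em blows down to} $g$ if there are numbers $\ell_n\to0$ and $r_n=o(\ell_n)$ with the following properties. The set $S_n$ is $\ell_n$-separated and, if $\Omega_n$ is the union of the balls of radius $r_n$ about its points, then
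\begin{enumerate}
\item[(a)] $\sup_{M\setminus\Omega_n}|g_n-g|\to0$;
\item[(b)] $\sigma_n^*g\leq(1+o(1))g_n$ on $X_n$;
\item[(c)] the components of $\sigma_n^{-1}(\Omega_n)$ have diameter $O(r_n)$ and volume $O(r_n^4)$.
\end{enumerate}
This implies Gromov--Hausdorff convergence. Indeed, (b) bounds distances from below. A minimizing geodesic in $M$ meets $O(1/\ell_n)$ of the balls, and by (c) each can be crossed at cost $O(r_n)$. This bounds distances from above.

\begin{result}\label{resA}
Let $(M,g)$ be a closed, connected, oriented Riemannian $4$-manifold, and let $\phi$ be a smooth function with
$$
W^++\frac{s}{12}I>\phi I.
$$
Then for every sufficiently large $N$ there is a blow-up $\sigma_N:M\sharp N\OCP\to M$ carrying an unobstructed ASD metric $g_N$ of scalar curvature $12\,\phi\circ\sigma_N$. As $N\to\infty$, the metrics $g_N$ blow down to $g$.
\end{result}

\begin{proof}
Apply Proposition~\ref{sol} with $\eta=1$ and $B=\cR_g-\phi I$, and put $g_N=\ell^2\gamma$. For the convergence take $r_N=\ell^{3/2}$, which is $\ell^{1/2}$ in the rescaled metric. Since $\ve=\ell$, (a) follows from \eqref{fin1}. Then (b) and (c) follow from \eqref{fin2} and the inequality $\bb_a\geq e$.
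\end{proof}

\subsubsection{Remark}
Every closed oriented Riemannian $4$-manifold is therefore a limit of ASD manifolds with one fixed constant scalar curvature. Every metric of positive curvature operator on $S^4$ is a limit of {\em scalar-flat} ASD metrics on $N\OCP$.

\subsection{Positive and zero scalar curvature}
Call a metric {\em locally K\"ahler} if its universal cover has a non-zero parallel self-dual $2$-form.

\begin{result}\label{resB}
For a closed, connected, oriented $4$-manifold $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] Some $M_N$, $N\geq0$, has a metric with $W^++\frac s{12}I>0$.
\item[(ii)] Some $M_N$ has an ASD metric of positive scalar curvature.
\item[(iii)] Some $M_N$ has a scalar-flat ASD metric that is not locally K\"ahler.
\end{enumerate}
When they hold, every $M_N$ with $N$ large has unobstructed metrics of both kinds {\rm(ii)} and {\rm(iii)}.
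\end{result}

\begin{proof}
It is immediate that (ii) implies (i).

Assume (i). Apply Theorem~\ref{resA} with $\phi$ a small positive constant, and also with $\phi=0$. For all large $N$ this gives unobstructed ASD metrics on $M_N$ with $s>0$ and with $s=0$. We must check that the latter is not locally K\"ahler.

For a self-dual $2$-form on a closed $4$-manifold, the Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
2\|d\omega\|^2=\|\nabla\omega\|^2+2\int\big\langle((\operatorname{tr}\cR)I-\cR)\omega,\omega\big\rangle.
\end{equation}
Applied to the metric with $s>0$, it shows that every finite cover of $M_N$ has $b^+=0$.

If the scalar-flat metric were locally K\"ahler, the parallel self-dual forms on its universal cover would make up a space of dimension $1$ or $3$. In the first case, one of them would descend to a cover of degree at most two. In the second case the metric would be Ricci-flat, and by the Cheeger--Gromoll theorem a finite cover would be simply connected or a flat torus. Either way some finite cover would have $b^+>0$, a contradiction. So (i) implies (ii), (iii) and the last assertion.

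Assume (iii), and run Ricci flow $g(\tau)$ from the given metric. In Hamilton's normalization \cite{Ha},
$$
\partial_\tau\cR=\Delta\cR+\cR^2+2\cR^{\#}+\Phi\Phi^*,
$$
where $\cR^\#$ is the matrix of cofactors and $\Phi:\Lambda^-\to\Lambda^+$ is the trace-free Ricci block. The zeroth-order terms are non-negative when $\cR\geq0$, and $\cR=0$ initially. By Hamilton's weak and strong maximum principles (\cite[\S\S4, 8]{Ha}, \cite[Ch.~12]{Ch}), $\cR\geq0$, and for small $\tau>0$ its kernel is a parallel subbundle of $\Lambda^+$, of rank independent of $\tau$.

If this rank is $1$ or $2$, then $\Lambda^+$ has a parallel line subbundle. If it is $3$, the equation gives $\Phi=0$, so $\Lambda^+$ is flat. In these cases $g(\tau)$ is locally K\"ahler for all small $\tau>0$. A subsequence of its parallel forms of unit length then converges as $\tau\to0$, so $g(0)$ is locally K\"ahler, contrary to hypothesis. Hence the rank is $0$, which is (i).
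\end{proof}

\subsubsection{Remark}
The inequality in (i) must be strict. The Fubini--Study metric on $\CX P^2$ has $\cR\geq0$ and $s>0$, but every blow-up has $b^+=1$, so (ii) fails.

\subsection{Stable uniqueness}

\begin{result}\label{resC}
Let $\DD$ be the closed unit ball in $\RE^m$, $m\geq1$, and let $g_t$, $t\in\partial\DD$, be a smooth family of ASD metrics on $M$. For every sufficiently large $N$ there are a set $S\subset M$ of $N$ points, a smooth family of blow-ups $\sigma_t:M_N\to M$ at $S$ for $t\in\DD$, and a continuous family of unobstructed ASD metrics $\widetilde g_t$ on $M_N$ for $|t|<1$, such that as $t\to t_0\in\partial\DD$:
\begin{enumerate}
\item[(i)] $(\sigma_t)_*\widetilde g_t\to g_{t_0}$ in $C^2$ on compact subsets of $M\setminus S$;
\item[(ii)] near each exceptional sphere, a rescaling of $\widetilde g_t$ converges to the Burns metric.
\end{enumerate}
If the family extends over $\DD$ as a smooth family of metrics with $\cR>0$, then the $\widetilde g_t$ can be chosen to have positive scalar curvature.
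\end{result}

\begin{proof}
The space of metrics is convex, so the family extends smoothly over $\DD$. After composing with a smooth map $\DD\to\DD$, we may assume that $g_t=g_{t/|t|}$ for $|t|\geq1/2$. Choose a smooth function $\eta:\DD\to[0,1]$ that equals $1$ for $|t|\leq1/2$ and vanishes exactly on $\partial\DD$.

Let $b$ be a constant so large that $B_t=W^+_t+bI>0$ for all $t$, and put $\phi_t=s_t/12-\eta b$. For each $t$, either $\eta=1$ or $W^+_t=0$. Hence
$$
\cR_{g_t}-\phi_tI=W^+_t+\eta bI=\eta B_t,
$$
which is \eqref{hyp}. Take $\widetilde g_t=\ell^2\gamma$, with $\gamma$ as in Proposition~\ref{sol}. As $t\to\partial\DD$, $\ell$ stays fixed while $\ve=\ell\sqrt\eta\to0$. So (i) follows from \eqref{fin1}, and (ii) from \eqref{fin2}.

If the extension has $\cR>0$, take instead the function $b=(1-\vartheta)s_t/12$, with $\vartheta>0$ small. Then $B_t>0$ and $\phi_t\geq\vartheta s_t/12>0$.
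\end{proof}

The case $m=1$ says that any two ASD metrics on $M$ become deformation equivalent after blowing up.

\section{A necessary condition}

Some curvature inequality is needed in Theorem~\ref{resA}. Let $\mu_1\leq\mu_2\leq\mu_3$ be the eigenvalues of $\cR_g$. The next result is analogous to the preservation of lower scalar curvature bounds under $C^0$ limits \cite{Gr,Ba}.

\begin{result}\label{resD}
Let $\kappa$ be a constant. If ASD metrics $g_n$ of scalar curvature at least $12\kappa$ blow down to $g$, then $\mu_1+\mu_2\geq2\kappa$ everywhere.
\end{result}

\begin{proof}
Let $\omega$ be a smooth $g$-self-dual form on $M$. The volume of $\sigma_n^{-1}(\Omega_n)$ is $O(r_n^4/\ell_n^4)\to0$. So by \S\ref{conv} the $g_n$-anti-self-dual part $\xi_n$ of $\sigma_n^*\omega$ tends to $0$ in $L^2$.

By Hodge theory $\xi_n=\xi_n^0+d^-\tau_n$, with $\xi^0_n$ harmonic and anti-self-dual, and
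$$
\|\xi_n^0\|\leq\|\xi_n\|,\qquad \|d\tau_n\|^2=2\|d^-\tau_n\|^2\leq2\|\xi_n\|^2.
$$
Thus $\omega_n=\sigma_n^*\omega-\xi_n^0-d\tau_n$ is self-dual, $\|\omega_n-\sigma_n^*\omega\|\to0$, and $d\omega_n=\sigma_n^*d\omega$. In particular $\|\omega_n\|\to\|\omega\|$ and $\|d\omega_n\|\to\|d\omega\|$. Put $u_n=|\omega_n|$. By \eqref{weitz} and Kato's inequality,
$$
2\|d\omega_n\|^2\geq\|du_n\|^2+4\kappa\|\omega_n\|^2.
$$

Restrict $u_n$ to $M\setminus\Omega_n$. The balls of radius $2r_n$ are disjoint, so the rescaled extension operator from an annulus to a ball extends these functions to a bounded sequence in $W^{1,2}(M)$. Since the volume of $\Omega_n$ tends to $0$, the sequence converges weakly to $|\omega|$, and the forms $1_{M\setminus\Omega_n}du_n$ converge weakly in $L^2$ to $d|\omega|$. Therefore
$$
2\|d\omega\|^2\geq\big\|d|\omega|\big\|^2+4\kappa\|\omega\|^2.
$$

Now fix $p\in M$. Let $\omega_0$ be a local self-dual form of unit length with $\nabla\omega_0=0$ and $\cR_g\omega_0=\mu_3\omega_0$ at $p$. Take $\omega=u\omega_0$, with $u$ supported near $p$. Comparing the last inequality with \eqref{weitz} for $g$ gives
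$$
\int u^2\Big(|\nabla\omega_0|^2+2\operatorname{tr}\cR_g-2\langle\cR_g\omega_0,\omega_0\rangle-4\kappa\Big)\geq0.
$$
Letting the support of $u$ shrink to $p$ proves the theorem.
\end{proof}

\subsubsection*{Remark}
Theorems~\ref{resA} and~\ref{resD} give the same threshold for $\kappa$ whenever $\mu_1=\mu_2$. This is so if $g$ is ASD, or is conformal to a K\"ahler metric with $s\geq0$. For general $g$ we do not know whether the true threshold is $\mu_1$ or $(\mu_1+\mu_2)/2$. Positivity of the latter is the half-positive isotropic curvature condition of \cite{RiS}.

\begin{thebibliography}{99}

\bibitem{AP} C.~Arezzo and F.~Pacard, {\em Blowing up K\"ahler manifolds with constant scalar curvature II}, Ann. of Math. 170 (2009).

\bibitem{Ba} R.~Bamler, {\em A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{Ch} B.~Chow et al., {\em The Ricci flow: techniques and applications, Part II}, Amer. Math. Soc., 2008.

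\bibitem{CM} D.~Cioranescu and F.~Murat, {\em Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, vol.~II, Pitman, 1982.

\bibitem{DF} S.~Donaldson and R.~Friedman, {\em Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity 2 (1989).

\bibitem{F} A.~Floer, {\em Self-dual conformal structures on $l\CX P^2$}, J. Differential Geom. 33 (1991).

\bibitem{GG} A.~R.~Gover and M.~Gursky, {\em The anti-self-dual deformation complex and a conjecture of Singer}, J. Reine Angew. Math. (2024).

\bibitem{Gr} M.~Gromov, {\em Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{Ha} R.~Hamilton, {\em Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem{Hi} N.~Hitchin, {\em Linear field equations on self-dual spaces}, Proc. Roy. Soc. London A 370 (1980).

\bibitem{J} D.~Joyce, {\em Explicit construction of self-dual $4$-manifolds}, Duke Math. J. 77 (1995).

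\bibitem{Ka} M.~Kalafat, {\em Scalar curvature and connected sums of self-dual $4$-manifolds}, J. Eur. Math. Soc. 13 (2011).

\bibitem{KLP} J.~Kim, C.~LeBrun and M.~Pontecorvo, {\em Scalar-flat K\"ahler surfaces of all genera}, J. Reine Angew. Math. 486 (1997).

\bibitem{KS} A.~Kovalev and M.~Singer, {\em Gluing theorems for complete anti-self-dual spaces}, Geom. Funct. Anal. 11 (2001); arXiv:math/0009158.

\bibitem{L86} C.~LeBrun, {\em On the topology of self-dual $4$-manifolds}, Proc. Amer. Math. Soc. 98 (1986).

\bibitem{L91} C.~LeBrun, {\em Explicit self-dual metrics on $\CX P_2\#\cdots\#\CX P_2$}, J. Differential Geom. 34 (1991).

\bibitem{LM} C.~LeBrun and B.~Maskit, {\em On optimal $4$-dimensional metrics}, J. Geom. Anal. 18 (2008).

\bibitem{LP} J.~Lee and T.~Parker, {\em The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).

\bibitem{Lo} J.~Lohkamp, {\em Scalar curvature and hammocks}, Math. Ann. 313 (1999).

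\bibitem{Po} Y.~S.~Poon, {\em Compact self-dual manifolds with positive scalar curvature}, J. Differential Geom. 24 (1986).

\bibitem{RiS} T.~Richard and H.~Seshadri, {\em Positive isotropic curvature and self-duality in dimension $4$}, Manuscripta Math. 149 (2016).

\bibitem{RoS} Y.~Rollin and M.~Singer, {\em Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. 162 (2005).

\bibitem{T89} C.~H.~Taubes, {\em The stable topology of self-dual moduli spaces}, J. Differential Geom. 29 (1989).

\bibitem{T92} C.~H.~Taubes, {\em The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992).

\end{thebibliography}

\end{document}
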